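\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,a4wide}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\hn}{\hat\nu}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\title[Uniqueness of the measure of maximal entropy]{Dynamics of cohomologically hyperbolic meromorphic maps: uniqueness of the measure of maximal entropy}
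\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold, one of whose dynamical degrees $\la$ exceeds all the others. We prove that $f$ has at most one invariant measure of entropy $\log\la$. When it exists, this measure has the $K$ property and is the limit of an explicit sequence. No stability, energy or integrability assumption is made. This answers a question of Diller, Dujardin and Guedj, and proves the uniqueness part of Guedj's conjecture in every dimension. The proof does without Pesin theory, and relies on a sharp B\'ezout inequality for positive closed currents.
\end{abstract}

\maketitle

\section*{Introduction}

This article deals with the uniqueness of the measure of maximal entropy for meromorphic maps. In \cite{DDG3}, Diller, Dujardin and Guedj showed that a large class of surface maps with small topological degree carry a canonical measure of maximal entropy, and they asked whether there can be another one. We prove that there cannot. The answer is the same in every dimension, and it requires none of the hypotheses that were used to construct the measure.

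\medskip

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of dimension $k\geq1$, and $f:X\dashrightarrow X$ is a dominant meromorphic map with indeterminacy set $I_f$. Its dynamical degrees are
$$\la_i=\lim_{n\to\infty}\Big(\int_X\omega^{k-i}\wedge (f^n)^*\omega^i\Big)^{1/n},\qquad 0\leq i\leq k.$$
Our only assumption is that $f$ is \emph{cohomologically hyperbolic}: for some $p$,
$$\la:=\la_p>\la_i\quad\text{for all } i\neq p.$$
Necessarily $p\geq 1$. We put $q=k-p$. Surface maps with small topological degree are the case $k=2$, $p=1$.

\step{Measures of maximal entropy.}
An \emph{invariant measure} is a Borel probability measure $\nu$ such that $\nu(I_f)=0$ and $f_*\nu=\nu$. Its entropy is at most $\log\la$ \cite{Gr,DS1,DS2,G1}, and we say that $\nu$ has \emph{maximal entropy} when equality holds. Guedj conjectured that such a measure exists, is unique, is mixing and hyperbolic, and describes the distribution of saddle periodic points \cite{G1,G3}.

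The measure $\nu$ is \emph{adapted} if it integrates the logarithm of the distance to the indeterminacy and critical sets. This is the condition under which Pesin theory is available. It can fail for the canonical measure itself \cite[\S4.4]{DDG2}, and there is no reason for a competitor to satisfy it. For this reason it was suggested in \cite{DDG3} to restrict the uniqueness problem to adapted measures.

\step{The equilibrium sequence.}
Following De Th\'elin and Vigny \cite{dTV}, consider the probability measures
$$\nu_n=\frac1{nD_n}\sum_{j=0}^{n-1}f^j_*\big(\omega^q\wedge (f^n)^*\omega^p\big),\qquad D_n=\int_X\omega^q\wedge (f^n)^*\omega^p .$$
They proved that a cluster value of $(\nu_n)$ has maximal entropy under an integrability condition along the corresponding subsequence.

\sep

Here is our main result.

\begin{theo}\label{thm:main}
A cohomologically hyperbolic meromorphic self-map of a compact K\"ahler manifold has at most one measure of maximal entropy. If $\nu$ is such a measure, then
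\begin{enumerate}[i.]
\item $\nu_n$ converges weakly to $\nu$;
\item $\nu$ gives no mass to proper analytic subsets;
\item the natural extension of $\nu$ has the $K$ property, so $\nu$ is mixing of all orders.
\end{enumerate}
\end{theo}

The map need not be algebraically stable, Green currents are not assumed to exist, and the measures need not be adapted. The theorem does not assert that a measure of maximal entropy exists, and it says nothing about Lyapunov exponents or periodic points. It does reduce the existence problem to a single candidate.

Uniqueness was known in dimension one \cite{Ly,Ma} and when $p=k$ \cite{BrDu,G2,DS3}. It was also known for several classes of automorphisms: H\'enon maps \cite{BLS}, automorphisms of surfaces \cite{Ca}, regular automorphisms of $\C^k$ \cite{dT2}, and K\"ahler automorphisms with simple action on cohomology \cite{dTD}. The closest result to ours is the recent one of Luo and Zhou \cite{LZ}, obtained by symbolic dynamics. They prove that there are finitely many \emph{adapted} ergodic measures of maximal entropy. They also prove that there is at most one adapted measure of maximal entropy if $f$ has at most $\la^n+o(\la^n)$ isolated points of period $n$, and they verify this bound for algebraically stable maps of surfaces and of projective spaces. Theorem \ref{thm:main} removes both restrictions from their uniqueness statement. In their setting they obtain in addition the Bernoulli property and the equidistribution of periodic points, which we do not.

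\medskip

The main new tool has no dynamical content. Fix a smooth probability density $\phi$ supported in the unit ball of $\C^k$, and put $\phi_\delta(\zeta)=\delta^{-2k}\phi(\zeta/\delta)$. Let $S^-$ and $S^+$ be closed strongly positive currents, of bidimensions $(p,p)$ and $(q,q)$, on a compact K\"ahler manifold $Y$ of dimension $k=p+q$. Let $z:U\to\C^k$ be a holomorphic embedding of an open set $U\subset Y$, not necessarily connected. Convolution in the coordinates $z$ gives positive measures
$$\tau_\delta=(S^-*\phi_\delta)\wedge S^+,$$
defined on any compact subset of $U$ when $\delta$ is small. We say that a finite positive measure $\tau$ on $U$ is \emph{subordinate} to $(S^-,S^+)$ if $\tau(O)\leq\liminf_{\delta\to0}\tau_\delta(O)$ for every open set $O\Subset U$.

\begin{theo}\label{thm:bezout}
If $\tau$ is subordinate to $(S^-,S^+)$ and gives no mass to proper analytic subsets of $Y$, then for every K\"ahler form $\beta$ on $Y$,
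$$\tau(U)\int_Y\beta^k\leq\binom kp\int_YS^-\wedge\beta^p\int_YS^+\wedge\beta^q.$$
\end{theo}

For products of nef classes this is the reverse Khovanskii--Teissier inequality of Popovici and Lehmann--Xiao \cite{Po,LX}, and we borrow their use of Yau's theorem. The limits of $\tau_\delta$ are closely related to the densities of Dinh and Sibony \cite{DS4}. Our currents may have arbitrary bidegree and may be carried by pluripolar sets, and we shall need the exact constant.

\sep

Theorem \ref{thm:main} completes every known construction of a measure of maximal entropy. Here are the main instances.

\begin{coro}
Each of the following is the only measure of maximal entropy of the corresponding map.
\begin{enumerate}[i.]
\item The measure $T^+\wedge T^-$ of \cite{DDG3}, for an algebraically stable surface map with small topological degree and finite energy. This covers the birational maps of \cite{BD,Du} and the polynomial maps of $\C^2$ with small topological degree.
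\item The measure of Diller and Roeder \cite{DR}, for toric surface maps that have no algebraically stable model.
\item The measures of \cite{dTV,Vi}, for generic birational and rational maps of $\mathbf P^k$.
\end{enumerate}
\end{coro}

Background on degrees and on entropy is gathered in \S\ref{sec:degrees} and \S\ref{sec:ergodic}, and \S\ref{sec:outline} describes the strategy. The local study of a measure of maximal entropy takes up \S\ref{sec:bowen} to \S\ref{sec:positive}. Theorem \ref{thm:bezout} is proved in \S\ref{sec:bezout}, which can be read on its own. The two parts are combined in \S\ref{sec:squaring} and \S\ref{sec:end}.

\section{Preliminaries on orbit spaces and degrees}\label{sec:degrees}

We write $d$ for the distance on $X$. We fix a nonempty proper analytic subset $\Sigma$ outside which $f$ is holomorphic and locally invertible. The letter $C$ denotes constants that may change from line to line.

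\subsection{Orbit spaces.}
For an interval of integers $I=[a,b]$, let $\Gamma_I\subset X^I$ be the closure of the set of sequences $(y_j)$ such that $y_j\notin I_f$ and $y_{j+1}=f(y_j)$ for $a\leq j<b$. This is an irreducible analytic set of dimension $k$, whose points we call \emph{orbits}. If $[a',b']\subset I$, the projection $\Gamma_I\to\Gamma_{[a',b']}$ is onto and has degree $\la_k^{a'-a}$.

Let $\omega_j$ be the pull-back of $\omega$ by the $j$-th coordinate. Integrals over $\Gamma_I$ are computed on K\"ahler desingularizations, and we often omit wedge signs. Put
$$\mu_I=\omega_a^q\,\omega_b^p,\qquad \mu_n=\mu_{[0,n]}.$$
The measure $\mu_n$ has mass $D_n$, and $\nu_n$ is the average of the images of $\mu_n/D_n$ under the first $n$ coordinates.

We use Lelong's inequality in the following form. Let $w_j\geq1$ be weights, and give $X^I$ the distance $(\sum w_jd(y_j,y'_j)^2)^{1/2}$. An analytic set of pure dimension $e\leq k$ has volume at least $cs^{2e}$, for the form $\sum w_j\omega_j$, in any ball of radius $s\leq r_0$ centered on it. The constants $c$ and $r_0\leq1$ depend only on $X$. Indeed the ball lies in a product of charts where the metric is Euclidean up to a factor $2$, and Lelong's constant does not depend on the ambient dimension.

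\subsection{Mixed degrees.}
Let $\alpha_1,\dots,\alpha_k,\beta$ be closed semipositive $(1,1)$-forms on a compact K\"ahler manifold of dimension $k$. For $0\leq s\leq k$ we have
\begin{equation}\label{eq:rkt}
\int\beta^k\int\alpha_1\cdots\alpha_k\leq\binom ks\int\alpha_1\cdots\alpha_s\,\beta^{k-s}\int\beta^s\alpha_{s+1}\cdots\alpha_k .
\end{equation}
See \cite{Po,LX}; this is also the smooth case of Theorem \ref{thm:bezout}. The case $s=k-1$ gives an \emph{exchange principle}: in such an intersection number, a factor $\alpha$ can be replaced by $\beta$ at the cost of the constant $k\int\alpha\beta^{k-1}/\int\beta^k$. This constant is unchanged by generically finite pull-backs.

The next lemma is known. The inequality is a form of the estimates of \cite{DS2,dT1}. The limit is due to Hu \cite{Hu}, and we reproduce a version of his argument, which uses the Ptolemy inequality as in \cite{HJ}.

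\begin{lem}\label{lem:degrees}
The limit $D_\infty=\lim D_n/\la^n$ exists and lies in $(0,\infty)$. There is $\theta<1$ such that for all $a=j_0\leq j_1\leq\dots\leq j_k\leq b$,
$$\int_{\Gamma_{[a,b]}}\omega_{j_1}\cdots\omega_{j_k}\leq C\la^{b-a}\,\theta^{(b-a)-(j_{q+1}-j_q)}.$$
\end{lem}

\begin{proof}
Put $j_{k+1}=b$ and $D_n^{(i)}=\int_{\Gamma_{[0,n]}}\omega_0^{k-i}\omega_n^i$. Apply \eqref{eq:rkt} with $\beta=\omega_t$, where $j_s\leq t\leq j_{s+1}$. The factor $\la_k^{t-a}$ appears on both sides, and we get
$$\int_{\Gamma_{[a,b]}}\omega_{j_1}\cdots\omega_{j_k}\leq C\int_{\Gamma_{[a,t]}}\omega_{j_1}\cdots\omega_{j_s}\omega_t^{k-s}\int_{\Gamma_{[t,b]}}\omega_t^s\omega_{j_{s+1}}\cdots\omega_{j_k}.$$
In particular $D_{m+n}\leq CD_mD_n$, so $D_n\geq \la^n/C$. Cutting successively at $j_1,\dots,j_k$ gives
\begin{equation}\label{eq:cut}
\int_{\Gamma_{[a,b]}}\omega_{j_1}\cdots\omega_{j_k}\leq C\prod_{s=0}^kD^{(k-s)}_{j_{s+1}-j_s}.
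\end{equation}
Choose $\theta<1$ with $D_n^{(i)}\leq C(\theta\la)^n$ for $i\neq p$. It remains to prove the first assertion, which is clear if $q=0$.

On $\Gamma_{[0,n+1]}$ put $M_{s,t}=\int\omega_0^{q-s}\omega_1^s\omega_n^{p-t}\omega_{n+1}^t$. By the exchange principle, $M_{s,t}\geq\la^n/C$. For $s<q$ and $t<p$ consider the bilinear form
$$Q(\alpha,\alpha')=\int\alpha\,\alpha'\,\omega_0^{q-1-s}\omega_1^s\omega_n^{p-1-t}\omega_{n+1}^t.$$
It has at most one positive eigenvalue, by the Hodge index theorem \cite{DN}. Take its Gram matrix on $(\omega_0,\omega_1,\omega_n,\omega_{n+1})$ and replace the diagonal by zero. The new matrix has trace zero and still has at most one positive eigenvalue, so its determinant is nonpositive. This determinant equals $-(u+v+w)(-u+v+w)(u-v+w)(u+v-w)$, where
$$u^2=M_{s,t}M_{s+1,t+1},\quad v^2=M_{s+1,t}M_{s,t+1},\quad w^2=Q(\omega_0,\omega_1)Q(\omega_n,\omega_{n+1}).$$
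Hence $|u-v|\leq w$. By \eqref{eq:cut}, $w\leq C(\theta\la)^n$, so $u^2/v^2=1+O(\theta^n)$. Multiplying over $s$ and $t$,
$$\frac{D_n^2}{D_{n-1}D_{n+1}}=\frac{M_{0,0}M_{q,p}}{M_{q,0}M_{0,p}}=1+O(\theta^n).$$
Thus $D_{n+1}/D_n$ converges exponentially fast, necessarily to $\la$, and $D_n/\la^n$ has a positive finite limit.
\end{proof}

\section{Preliminaries on ergodic theory}\label{sec:ergodic}

From now on, and until \S\ref{sec:end}, $\nu$ is an \emph{ergodic} measure of maximal entropy. We realize its natural extension as a measure $\hn$ on $X^\Z$, carried by the bi-infinite orbits of $f$ and invariant under the shift $\sigma$. Put
$$B_I(x,s)=\{x'\in X^\Z:\ d(x'_j,x_j)\leq s\text{ for all }j\in I\}.$$
The shift is a homeomorphism of a compact metric space, so the Brin--Katok theorem \cite{BK} applies to $\sigma$ and $\sigma^{-1}$. It gives the following: for every $\eta>0$ and every small enough $s>0$, almost every $x$ satisfies
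\begin{equation}\label{eq:bk}
\hn(B_I(x,s))\leq\la^{-n}e^{\eta n}\quad\text{for } I=[0,n]\text{ and }I=[-n,0],\text{ when $n$ is large.}
\end{equation}

We now fix some constants. Choose $\kappa>0$ with $e^{2k\kappa}\theta\leq1$, and put
$$\eta=\kappa/7,\qquad s_n=e^{-\kappa n}.$$
Choose $r\leq r_0$ such that \eqref{eq:bk} holds with this $\eta$ and with $s=8r$.

The next lemma says that any measure gives a typical Bowen ball hardly more than a fraction $\la^{-|I|}$ of its mass, where $|I|$ is the length of $I$.

\begin{lem}\label{lem:share}
Let $\ell\geq0$, and for each $n$ let $m_n$ be a finite measure on $X^{[0,2n]}$. For $\hn$-almost every $x$ and all large $n$,
$$m_n\{y:\ d(y_j,x_j)\leq4r\text{ for }\ell\leq j\leq2n-\ell\}\leq\|m_n\|\,\la^{-2n}e^{4\eta n}.$$
The same holds for the intervals $[-2n,0]$.
\end{lem}

\begin{proof}
Let $F_n(x)$ be the left hand side. Let $G_n$ be the set of $x$ such that $\hn(B_{[\ell,2n-\ell]}(x,8r))\leq\la^{-2n}e^{3\eta n}$. By \eqref{eq:bk}, almost every $x$ lies in $G_n$ for large $n$. For fixed $y$, the points of $G_n$ that are $4r$-close to $y$ on $[\ell,2n-\ell]$ all lie in the $8r$-Bowen ball of any one of them. Fubini's theorem gives $\int_{G_n}F_n\,d\hn\leq\|m_n\|\la^{-2n}e^{3\eta n}$. We conclude by Markov's inequality and the Borel--Cantelli lemma.
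\end{proof}

\section{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

This section is informal and is not used later. The goal is to show that almost all the mass of $\mu_n$ lies on orbits that shadow a $\nu$-typical orbit. Since $\mu_n$ does not depend on $\nu$, uniqueness will follow.

We first need a substitute for Pesin theory (\S\ref{sec:bowen}). By Lemma \ref{lem:degrees}, a volume form that involves a time far from both ends of $I$ has mass exponentially smaller than $\la^{|I|}$. Lemma \ref{lem:share} and Lelong's inequality then show that typical Bowen balls are very thin in the middle, and that they miss $\Sigma$ there. This continues ideas of Gromov \cite{Gr} and De Th\'elin \cite{dT1}, and it needs no bound on the derivative of $f$. It implies that a typical orbit can be cut into pieces, and the pieces moved slightly, without losing intersection points (\S\ref{sec:pseudo}).

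Let $v$ be the fraction of the mass of $\mu_n$ that shadows $\nu$. Cutting at many times and counting shows that $v$ is bounded below (\S\ref{sec:positive}), as in Bowen's uniqueness argument \cite{Bo}. Cutting at a single time exhibits these orbits as intersection points of two closed currents, each of which carries a fraction $v$ of the available mass. A B\'ezout inequality then gives $v\leq Cv^2$. An arbitrary constant $C$ would only bound the number of ergodic measures of maximal entropy. We obtain $C=1$, hence $v=1$, by applying Theorem \ref{thm:bezout} on $\Gamma_{[0,N]}$ with $\beta=\omega_0+\omega_N$ and $N$ large (\S\ref{sec:squaring}).

\begin{exa}
Let $f$ be a surface automorphism of positive entropy, and let $T^\pm=\lim\la^{-n}(f^{\pm n})^*\omega$. The three integrals $\int T^+\wedge\omega$, $\int T^-\wedge\omega$ and $\int T^+\wedge T^-$ are all equal to $D_\infty$. For $\beta=\omega+(f^N)^*\omega$ and $\tau=T^+\wedge T^-$, both sides of Theorem \ref{thm:bezout} are equivalent to $2D_\infty^2\la^N$. So the inequality is asymptotically an equality, and the constant cannot be relaxed.
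\end{exa}

\section{The shape of Bowen balls}\label{sec:bowen}

For $x\in X^\Z$, an interval $I=[a,b]$ and $\ell\geq0$, put
$$A_I^\ell(x)=\{y\in\Gamma_I:\ d(y_j,x_j)\leq3r\text{ for }a+\ell\leq j\leq b-\ell\}.$$

\begin{pro}\label{prop:fine}
Let $\ell\geq0$ and let $H\subset X$ be a proper analytic subset. For $\hn$-almost every $x$ and all large $n$, both intervals $I=[0,2n]$ and $I=[-2n,0]$ have the following properties.
\begin{enumerate}[(a)]
\item The middle coordinates of the points of $A_I^\ell(x)$ are covered by $e^{5\eta n}$ balls of radius $s_n$.
\item Their first coordinates are covered by $e^{5\eta n}s_n^{-2q}$ balls of radius $s_n$, and their last coordinates by $e^{5\eta n}s_n^{-2p}$ such balls.
\item None of their middle coordinates lies in $H$.
\end{enumerate}
\end{pro}

\begin{proof}
We treat $I=[0,2n]$. Let $u\in\{0,n,2n\}$ and $\Omega=\sum_{j\in I}\omega_j+s_n^{-2}\omega_u$. We expand $\int\Omega^k$ and use Lemma \ref{lem:degrees}.

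If $u=n$, a term containing $\omega_n$ has $j_{q+1}-j_q\leq n$. It gains a factor $\theta^n$, which compensates for its weight because $s_n^{-2k}\theta^n\leq1$. If $u=0$, the same is true of the terms with more than $q$ factors $\omega_0$. If $u=2n$, it is true of the terms with more than $p$ factors $\omega_{2n}$. Hence
$$\int_{\Gamma_I}\Omega^k\leq Cn^k\la^{2n}s_n^{-2e},$$
where $e=0,q,p$ for $u=n,0,2n$ respectively.

Take a maximal $r$-separated subset of $A_I^\ell(x)$ for the weighted distance associated with $\Omega$. The balls of radius $r/2$ about its points are disjoint, have volume bounded below, and lie in the set considered in Lemma \ref{lem:share}. That lemma, applied to $m_n=\Omega^k$, shows that there are at most $Cn^ke^{4\eta n}s_n^{-2e}$ points. A weighted ball of radius $r$ projects at time $u$ into a ball of radius $s_n$. This proves (a) and (b).

For (c), choose a modification $X'\to X$, with a K\"ahler form $\omega'$, in which the preimage of $H$ is contained in a divisor $\Delta$. Let $\Gamma'\subset X^I\times X'$ be the graph of the lift of the coordinate $y_n$ to $X'$. It maps onto $\Gamma_I$. Let $\Delta'$ be the divisor cut out by $\Delta$ on $\Gamma'$, and put $\Omega'=\omega'+\sum\omega_j$. By the exchange principle and Lemma \ref{lem:degrees},
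$$\int_{\Delta'}(\Omega')^{k-1}\leq C\int_{\Gamma'}\omega'(\Omega')^{k-1}\leq C\int_{\Gamma_I}\omega_n\Big(\sum\omega_j\Big)^{k-1}\leq Cn^k\theta^n\la^{2n}.$$
Let $m_n$ be the image in $\Gamma_I$ of the volume measure of $\Delta'$. If some $y\in A_I^\ell(x)$ had $y_n\in H$, then Lelong's inequality at a point of $\Delta'$ above $y$ would bound the left hand side in Lemma \ref{lem:share} from below by a positive constant. But the right hand side is at most $Cn^k\theta^ne^{4\eta n}$, which tends to $0$.
\end{proof}

Since $x$ belongs to its own Bowen balls, (c) shows that $\nu(H)=0$. By (a), a \emph{connected} subset of $A_I^\ell(x)$ has diameter at most $2s_ne^{5\eta n}=2e^{-2\eta n}$ at the middle time.

Call an interval of length $2n$ \emph{$\ell$-fine} for $x$ if (a), (b) and (c) hold with $H=\Sigma$. By stationarity, $[-n,n]$ is $0$-fine with probability tending to $1$. Fix an infinite set $\cN$ of integers along which the probabilities of failure are summable. Fix also an open set $U_0$ with $\nu(U_0)=1$ that embeds in $\C^k$, for instance a finite disjoint union of coordinate domains.

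Only countably many conditions are involved in what follows. So there are a compact set $R\subset X^\Z$ with $\hn(R)>0.99$, and increasing integers $L_\ell>\ell$, with these properties.
\begin{itemize}
\item[-] Every $x\in R$ is an orbit that avoids $\Sigma$, and $x_0\in U_0$.
\item[-] Put $R_\ell=\bigcup_{|a|\leq\ell}\sigma^aR$. If $x\in R_\ell$ and $n\geq L_\ell$, then $[0,2n]$ and $[-2n,0]$ are $\ell$-fine for $x$. If moreover $n\in\cN$, then $[-n,n]$ is $0$-fine for $x$.
\end{itemize}
By ergodicity, $\hn(R_\ell)\to1$. For each of these intervals, compactness makes (c) uniform in $x\in R_\ell$: the middle coordinates stay at a positive distance from $\Sigma$. Choose a sequence $\varsigma_\ell$ decreasing to $0$ such that $\varsigma_\ell$ is a lower bound for this distance for the sets $A^{\ell'}_{[0,2n]}(x)$ and $A^{\ell'}_{[-2n,0]}(x)$, whenever $\ell'\leq\ell$, $x\in R_{\ell'}$ and $L_{\ell'}\leq n\leq L_\ell$.

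\begin{defi}
Let $0<\rho\leq r$. An orbit $y\in\Gamma_{[a,b]}$ is \emph{$\ell$-attached to $x$ with precision $\rho$} if
\begin{itemize}
\item[-] $\sigma^ax$ and $\sigma^bx$ belong to $R_\ell$;
\item[-] $d(y_j,x_j)<\rho$ for $a+\ell\leq j\leq b-\ell$;
\item[-] $\dist(y_j,\Sigma)\geq\varsigma_\ell$ whenever $j$ is within $L_\ell$ of $a$ or $b$.
\end{itemize}
\end{defi}

\begin{lem}\label{lem:nest}
Suppose that these three conditions hold with $\ell$ replaced by $\ell^-$ at the left end and by $\ell^+$ at the right end, and with $\varsigma_\ell$ replaced by some $\varsigma>0$. If $\ell\geq\max(\ell^-,\ell^+)$, $\varsigma_\ell\leq\varsigma$ and $b-a\geq3L_\ell$, then $y$ is $\ell$-attached to $x$ with precision $\rho$.
\end{lem}

\begin{proof}
For $L_{\ell^-}\leq n\leq L_\ell$, the restriction of $y$ to $[a,a+2n]$ lies in $A^{\ell^-}_{[a,a+2n]}(x)$. Hence $\dist(y_{a+n},\Sigma)\geq\varsigma_\ell$. The right end is symmetric.
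\end{proof}

On long intervals, being $\ell$-attached is therefore a condition that weakens as $\ell$ increases. Since $R$ is compact and its orbits avoid $\Sigma$, the lemma also provides $\ell_1$ and $\rho_1\in(0,r]$ such that, for $N$ large and $\rho\leq\rho_1$,
\begin{equation}\label{eq:l1}
\begin{gathered}
\text{if }x\in R\cap\sigma^{-N}R,\ y\in\Gamma_{[0,N]}\text{ and }d(y_j,x_j)<\rho\text{ for all }j\in[0,N],\\
\text{then $y$ is $\ell_1$-attached to $x$ with precision $\rho$.}
\end{gathered}
\end{equation}

\section{Pseudo-orbits}\label{sec:pseudo}

\subsection{Slicing the measure $\mu_N$.}
Cover $X$ by the interiors of finitely many compact sets, each contained in a chart. Let $\cG$ be the disjoint union, over these charts, of the unit spheres of linear forms on $\C^k$, and let $\varpi$ be its rotation invariant measure. We view $g\in\cG$ as a holomorphic function on its chart, and we write $K_g$ for the corresponding compact set.

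A positive definite Hermitian form is the mean of $|g|^2$ against a positive density on the sphere. This density can be chosen continuously in terms of the form, for instance by using a Gaussian law. With a partition of unity we obtain a continuous function $a\geq0$ on $X\times\cG$, with $a(\cdot,g)$ supported in $K_g$, such that
$$\omega=\int_\cG a(\cdot,g)\,\tfrac i2\,\partial g\wedge\overline{\partial g}\ d\varpi(g).$$
For $\bg=(g_1,\dots,g_k)\in\cG^k$ put
$$\Phi_\bg(y)=\big(g_1(y_0),\dots,g_q(y_0),g_{q+1}(y_N),\dots,g_k(y_N)\big),$$
and let $a_\bg(y)$ be the product of the $k$ corresponding values of $a$. Say that $\bg$ is \emph{relevant} to $y$ if each $g_i$ is evaluated at a point of $K_{g_i}$. Then
\begin{equation}\label{eq:slice}
\omega_0^q\,\omega_N^p=\int a_\bg\,\Phi_\bg^*\Leb\ d\varpi^{\otimes k}(\bg),\qquad \Phi_\bg^*\Leb\leq C\,\omega_0^q\,\omega_N^p,
\end{equation}
where the inequality holds in a fixed neighborhood of the points to which $\bg$ is relevant.

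\subsection{Stability.}
Consider times $0=t_0<t_1<\dots<t_{J+1}=N$, with $J\geq0$. We call $t_1,\dots,t_J$ the \emph{cuts}, and the differences $t_{i+1}-t_i$ the \emph{gaps}. A \emph{pseudo-orbit} is a point
$$\bar y=(y^0,\dots,y^J)\in\prod_{i=0}^J\Gamma_{[t_i,t_{i+1}]},$$
and its \emph{jumps} are the distances $d(y^{i-1}_{t_i},y^i_{t_i})$. An orbit defines a pseudo-orbit with zero jumps. The distance between two pseudo-orbits is the maximum of the distances between their coordinates.

An orbit $y\in\Gamma_{[0,N]}$ is \emph{$\ell$-admissible} if it is $\ell$-attached with precision $r$ to some $x$ such that $\sigma^{t_i}x\in R_\ell$ for all $i$.

Let $\bg$ be relevant to $y$. Consider the connected sets of pseudo-orbits that contain $y$, that lie within distance $\e$ of $y$, and on which the jumps and $|\Phi_\bg-\Phi_\bg(y)|$ are at most $\delta$. We say that $(y,\bg)$ is \emph{$(\e,\delta)$-stable} if all the points of every such set are at distance less than $\e/2$ from $y$. Taking Hausdorff limits shows that the unstable pairs form a closed set.

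\begin{lem}\label{lem:stable}
For every $\ell$ and every small enough $\e>0$, there are $\delta>0$ and $n_0$ with the following property. If all gaps are at least $n_0$ and $y$ is $\ell$-admissible, then $(y,\bg)$ is $(\e,\delta)$-stable for all relevant $\bg$ outside a set of measure at most $\e$.
\end{lem}

Note that $\delta$ and $n_0$ do not depend on $J$ or $N$.

\begin{proof}
Take $\e\leq r$. A pseudo-orbit within $\e$ of $y$ is then within $2r$ of $x$ on $[\ell,N-\ell]$. At each stage we assume that the gaps are large enough.

\step{Step 1: distance to $\Sigma$.}
We claim that, if $\e$ is small in terms of $\ell$, then for every $T$ there is $c_T>0$ such that pseudo-orbits within $\e$ of $y$ are $c_T$-far from $\Sigma$ at all times within $T$ of some $t_i$.

For a time at distance $n\in[L_\ell,T]$ from $t_i$, apply the uniform version of (c) to the interval of length $2n$ that starts or ends at $t_i$. For a time $j$ closer to $t_i$, it is enough to bound $\dist(y_j,\Sigma)$ from below in terms of $\ell$. Near $0$ and $N$ this is part of the definition of attachment. Near a cut we have $\sigma^jx\in R_{\ell+L_\ell}$, and we apply (c) to an interval of fixed length centered at $j$.

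\step{Step 2: reduction to the times $t_i$.}
Let $\mathcal C$ be a connected set as in the definition of stability. Choose $T\geq L_\ell$ with $2e^{-2\eta T}<\e/2$. A time $j$ at distance $n\geq T$ from the nearest $t_i$ is the middle of an $\ell$-fine interval that starts or ends at $t_i$ and crosses no cut. By (a), the $j$-th coordinate moves by less than $\e/2$ on $\mathcal C$.

By Step 1, at the remaining times $f$ is invertible near $y_j$, with bounds depending only on $\ell$ and $T$. Since $\mathcal C$ is connected, it follows the local inverse branches. So there is a small $\varrho>0$ such that it suffices to prove that the coordinates at the times $t_i$ move by at most $3\varrho$ on $\mathcal C$.

\step{Step 3: the cuts.}
Choose $n\in\cN$ with $n\geq L_\ell$ and $2e^{-2\eta n}\leq\varrho$. By Step 1, if $\delta\leq\varrho$ is small enough, the first $n$ iterates of $y^{i-1}_{t_i}$ are well defined and stay within $r$ of the corresponding coordinates of $y^i$. Extending $y^{i-1}$ by these iterates, we map $\mathcal C$ continuously into $A^0_{[t_i-n,t_i+n]}(x)$. By (a), $y^{i-1}_{t_i}$ moves by at most $\varrho$. Hence $y^i_{t_i}$ moves by at most $2\varrho$.

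\step{Step 4: the ends.}
We treat the time $0$; the time $N$ is symmetric, with $p$ in place of $q$. Take $n\geq L_\ell$ large and $\delta\leq s_n$. By (b), the first coordinates of $\mathcal C$ are covered by $e^{5\eta n}s_n^{-2q}$ balls of radius $s_n$, which depend only on $x$.

Call such a ball \emph{active} if its center $w$ satisfies $\varrho\leq d(w,y_0)\leq3\varrho$ and $|g_i(w)-g_i(y_0)|\leq Cs_n$ for $i=1,\dots,q$. A given ball is active for a set of relevant $\bg$ of measure $O((s_n/\varrho)^{2q})$. By Markov's inequality, outside a set of $\bg$ of measure $O(\varrho^{-2q}e^{-\eta n})$ there are at most $e^{6\eta n}$ active balls. We take $n$ so large that this measure is at most $\e/2$, and that $2s_ne^{6\eta n}=2e^{-\eta n}<\varrho$.

Suppose that the first coordinate moved by more than $3\varrho$ on $\mathcal C$. Its distance to $y_0$ would take every value in $[3\varrho/2,5\varrho/2]$. The corresponding points lie in active balls, provided $C$ was chosen large enough. This is impossible, because the diameters of the active balls add up to less than $\varrho$.
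\end{proof}

\begin{cor}\label{cor:ball}
For every $\e>0$ there is $c(\e)>0$ such that, for $N$ large and $x\in R\cap\sigma^{-N}R$,
$$\mu_N\{y:\ d(y_j,x_j)<\e\text{ for }0\leq j\leq N\}\geq c(\e).$$
\end{cor}

\begin{proof}
We may assume that $\e$ is small. Take no cuts. By \eqref{eq:l1}, $x$ is $\ell_1$-admissible, so there is $\bg$ such that $(x,\bg)$ is $(\e,\delta)$-stable. Consider the component of $x$ in the set of orbits at distance less than $\e$ from $x$ with $|\Phi_\bg-\Phi_\bg(x)|<\delta$. By stability, $\Phi_\bg$ maps it properly to a ball of radius $\delta$ in $\C^k$. The fibers are compact analytic subsets of a product of coordinate balls, so they are finite, and the map is onto. We conclude by \eqref{eq:slice}.
\end{proof}

\subsection{The gluing inequality.}
Let $z:U\to\C^k$ be a holomorphic embedding of an open subset of $X$, and let $F\subset U$ be compact. For a pseudo-orbit whose coordinates at the cuts lie in $U$, put
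$$\zeta_i=z(y^i_{t_i})-z(y^{i-1}_{t_i}),\qquad\Theta_{i,\delta}=\zeta_i^*(\phi_\delta\Leb).$$
For a set $\cY$ of orbits, let $\cY^\e$ be its open $\e$-neighborhood among pseudo-orbits.

\begin{pro}\label{prop:glue}
For every $\ell$ and every small $\e>0$, there are $\delta_0$ and $n_0$ with the following property. Suppose that $\delta\leq\delta_0$, that all gaps are at least $n_0$, and that $\cY$ is a Borel set of $\ell$-admissible orbits whose coordinates at the cuts lie in $F$. Then
$$(1-\e)\,\mu_N(\cY)\leq\int_{\cY^\e}\omega_0^q\wedge\Theta_{1,\delta}\wedge\dots\wedge\Theta_{J,\delta}\wedge\omega_N^p .$$
\end{pro}

\begin{proof}
Take $\e'\leq\e$, and let $\delta'$ be given by Lemma \ref{lem:stable} for $\e'$. Choose $\delta_0$ so that, on $\cY^{\e'}$, the inequality $|\zeta_i|<\delta_0$ forces the $i$-th jump to be at most $\delta'$. Fix $\bg$ and $w\in\C^k$. Let $M$ be the set of pseudo-orbits in $\cY^{\e'}$ with $\Phi_\bg=w$ and $|\zeta_i|<\delta$ for all $i$. It is locally an analytic set, all of whose components have dimension at least $kJ$.

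Let $y\in\cY\cap M$ be such that $(y,\bg)$ is $(\e',\delta')$-stable. Its component in the intersection of $M$ with the open $\e'$-ball about $y$ lies within $\e'/2$ of $y$. It is therefore a connected component $M_y$ of $M$, and $\zeta=(\zeta_1,\dots,\zeta_J)$ maps $M_y$ properly to a product of $J$ balls of radius $\delta$. As in Corollary \ref{cor:ball}, the fibers are finite. So this map is a branched covering, and its generic fiber has at least as many points as its fiber over $0$.

The oscillation of $a_\bg$ on $M_y$ is at most a number $o(1)$ that tends to $0$ with $\e'$. Summing over the components, we get for almost every $\xi$ in the product of balls
$$\sum_{\substack{y\in\cY,\ \Phi_\bg(y)=w\\ (y,\bg)\text{ stable}}}\big(a_\bg(y)-o(1)\big)\ \leq\sum_{\bar y\in M,\ \zeta(\bar y)=\xi}a_\bg(\bar y).$$
Integrate against $\prod\phi_\delta(\xi_i)\,d\xi_i$, then in $w$ and $\bg$. By the area formula and the identity in \eqref{eq:slice}, the right hand side becomes at most the integral in the statement. By Lemma \ref{lem:stable} and both parts of \eqref{eq:slice}, the left hand side becomes at least $(1-C\e'-o(1))\mu_N(\cY)$. It remains to take $\e'$ small.
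\end{proof}

\section{A positive fraction of the volume}\label{sec:positive}

For a Borel set $E\subset X^\Z$, let $\cY_n^\ell(E,\rho)\subset\Gamma_{[0,n]}$ be the set of orbits that are $\ell$-attached with precision $\rho$ to some point of $E$. It is the intersection of an open set and a closed set. The central quantity of the proof is
$$V(\rho,\e)=\sup_\ell\ \liminf_{n\to\infty}\ \inf\Big\{\la^{-n}\mu_n\big(\cY_n^\ell(E,\rho)\big):\ \hn(E)\geq1-\e\Big\}.$$
By Lemma \ref{lem:nest}, the supremum is an increasing limit in $\ell$. The function $V$ is nondecreasing in $\rho$, nonincreasing in $\e$, and at most $D_\infty$.

\begin{pro}\label{prop:positive}
For every $\rho\in(0,r]$ we have $V(\rho,1/100)>0$.
\end{pro}

\begin{proof}
We may assume that $\rho\leq\rho_1$. Let $F\subset U_0$ be a compact neighborhood of $\{x_0:x\in R\}$. Apply Proposition \ref{prop:glue} with $\ell_1$, $F$ and a small $\e\leq\rho/2$, and fix $\delta=\delta_0$. Let $n$ be large and $\hn(E)\geq0.99$. We must bound
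$$v=\la^{-n}\mu_n\big(\cY_n^{\ell_1}(E,\rho)\big)$$
from below, independently of $n$ and $E$. We may assume that $v\leq1$.

Let $\eta'>0$, and choose a small $r'\leq\rho/2$ such that \eqref{eq:bk} holds for $\eta'$ and $s=2r'$. Put $N=Kn$, with $K$ large. Call $i\in\{0,\dots,K\}$ \emph{good} for $x$ if $\sigma^{in}x\in E\cap R$. Each $i$ is good with probability at least $0.98$. Hence, with probability at least $1/2$, the following all hold: $0$ and $K$ are good, at most $K/4$ indices are not good, and
$$\hn(B_{[0,N]}(x,2r'))\leq\la^{-N}e^{\eta'N}.$$
Among these $x$, a set of measure at least $2^{-K}$ shares the same good indices. This set contains at least $2^{-K}\la^Ne^{-\eta'N}$ points whose mutual distances on $[0,N]$ exceed $2r'$. Let $\cY$ be the union of the disjoint open $r'$-balls about these points in $\Gamma_{[0,N]}$. By Corollary \ref{cor:ball},
\begin{equation}\label{eq:low}
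\mu_N(\cY)\geq c(r')\,2^{-K}\la^Ne^{-\eta'N}.
\end{equation}

Now cut at the times $in$, where $0<i<K$ is good. The orbits in $\cY$ are $\ell_1$-admissible, and their coordinates at the cuts lie in $F$ if $r'$ is small. Moreover $\cY^\e\subset\prod\cY_i$, where $\cY_i$ is a translate of $\cY_n^{\ell_1}(E,\rho)$ if $t_{i+1}-t_i=n$, by \eqref{eq:l1}, and $\cY_i=\Gamma_{[t_i,t_{i+1}]}$ otherwise. At least $K/2$ gaps are equal to $n$.

On $\cY^\e$ we have $\Theta_{i,\delta}\leq C(\omega'_{t_i}+\omega''_{t_i})^k$, where $\omega'_{t_i}$ and $\omega''_{t_i}$ are the pull-backs of $\omega$ by $y^{i-1}_{t_i}$ and $y^i_{t_i}$. Expand the product in Proposition \ref{prop:glue}. Each factor $\Gamma_{[t_i,t_{i+1}]}$ must receive a form of bidegree $(k,k)$. The first one already has $\omega_0^q$, so it receives $(\omega'_{t_1})^p$. This leaves $(\omega''_{t_1})^q$ for the second one, and so on. Only one term survives, and
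$$\mu_N(\cY)\leq C^K\prod_i\mu_{[t_i,t_{i+1}]}(\cY_i)\leq C_1^K\la^Nv^{K/2}.$$
The constant $C_1$ does not depend on $n$, $E$, $\eta'$ or $K$. Compare with \eqref{eq:low}, take $K$-th roots, and let $K\to\infty$. We get $e^{-\eta'n}\leq2C_1\sqrt v$. Letting $\eta'\to0$ gives $v\geq(2C_1)^{-2}$.
\end{proof}

\section{A B\'ezout inequality for currents}\label{sec:bezout}

\begin{proof}[Proof of Theorem \ref{thm:bezout}]
By restriction we may assume that $\tau$ has compact support in $U$ and mass $M>0$. Fix a smooth function $0\leq\chi\leq1$ with compact support in $U$, equal to $1$ near the support of $\tau$. Fix $\e>0$. We write $T_\zeta$ for the translation by $\zeta$ in the coordinates $z$.

\step{Step 1: a Monge--Amp\`ere equation.}
Cut a neighborhood of the support of $\tau$ into small open sets with $\tau$-negligible boundaries, and scale $\tau_\delta$ down on each of them. This gives a sequence $\delta\to0$ and measures $\tau'_\delta\leq\tau_\delta$ that converge weakly to $\tau$. They are supported in a fixed compact subset of the interior of $\{\chi=1\}$.

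Choose $\gamma\in(0,1)$ and a smooth probability density $\tilde\phi$, supported in the ball of radius $2$, such that $\phi(\zeta)\leq(1+\e)\tilde\phi(\zeta+\zeta')$ whenever $|\zeta'|\leq\gamma$. Put
$$A^-=S^-*\tilde\phi_\delta,\qquad A^+=S^+*\phi_{\gamma\delta},\qquad\tau''_\delta=\tau'_\delta*\phi_{\gamma\delta}.$$
Then $\tau''_\delta$ is smooth, it converges to $\tau$, and $\tau''_\delta\leq(1+\e)A^-\wedge A^+$. By Yau's theorem \cite{Ya}, for small $\delta$ there is a K\"ahler form $\beta_\delta=\beta+dd^cu_\delta$, with $\sup u_\delta=0$, such that
$$\beta_\delta^k\geq(1-\e)\frac{\int\beta^k}{M}\,\tau''_\delta .$$

At every point we have
$$\beta_\delta^k\cdot(A^-\wedge A^+)\leq\binom kp(A^-\wedge\beta_\delta^p)\cdot(A^+\wedge\beta_\delta^q).$$
Indeed, by strong positivity it suffices to check this for decomposable forms, where it says that the determinant of $k$ unit vectors has modulus at most $1$. By the Cauchy--Schwarz inequality, every open set $E\subset\{\chi=1\}$ satisfies
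\begin{equation}\label{eq:cs}
\frac{1-\e}{1+\e}\,\frac{\int\beta^k}{M}\,\tau''_\delta(E)^2\leq\binom kp\int_EA^-\wedge\beta_\delta^p\int_EA^+\wedge\beta_\delta^q .
\end{equation}
The forms $A^\pm$ are only defined locally, so the last two integrals cannot be computed in cohomology. To estimate them we shall extend the translates of $u_\delta$ to the whole of $Y$.

\step{Step 2: regularization.}
After extraction, $u_\delta\to u$ in $L^1$. Fix a small $c>0$. By Siu's theorem, the set $H$ where the Lelong number of $u$ is at least $c/2$ is a proper analytic subset. From now on the constants $C$ are independent of $c$, $H$ and $\delta$. All assertions hold for $\delta$ small enough, depending on $c$ and on the compact sets involved.

We claim that there is a continuous function $W=W_\delta$ on $Y$ with $dd^cW\geq-(1+Cc)\beta$ such that, for each fixed $t>0$ and on each compact subset of $Y\setminus H$,
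\begin{equation}\label{eq:W}
\Big|\sup_{B(x,t\delta)}u_\delta-W(x)\Big|\leq C_t\,c .
\end{equation}
This is the Kiselman--Demailly regularization \cite{Ki,De}. Take a finite atlas of coordinate balls, with potentials $b_\alpha$ for $\beta$, and shrink the balls slightly. Let $M_\alpha(x,s)$ be the supremum of $b_\alpha+u_\delta$ on the Euclidean ball of center $x$ and radius $s$. It is an increasing convex function of $\log s$. Put
$$W_\alpha(x)=\inf_{0<s\leq\delta}\big(M_\alpha(x,s)-c\log(s/\delta)\big)-b_\alpha(x).$$
This function is continuous, and $dd^cW_\alpha\geq-\beta$ by Kiselman's minimum principle. A change of chart distorts balls by a bounded factor, so $|W_\alpha-W_{\alpha'}|\leq Cc$ on overlaps. Let $\vartheta_\alpha\leq0$ be smooth functions, equal to $-1$ near the boundaries of the balls and to $0$ on smaller balls that cover $Y$. For $C$ large enough, $W=\max_\alpha(W_\alpha+Cc\,\vartheta_\alpha)$ is continuous and has the required positivity.

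At a point of $Y\setminus H$, the convex function associated with $b_\alpha+u$ has a chord of slope less than $c/2$. By Hartogs' lemma and $L^1$ convergence, the corresponding chord of $M_\alpha(x,\cdot)$ has slope less than $c$ for $x$ nearby and $\delta$ small. By convexity, $M_\alpha(x,\cdot)$ then has slope less than $c$ at all smaller radii. So the infimum defining $W_\alpha(x)$ is attained at $s=\delta$, and \eqref{eq:W} follows.

\step{Step 3: the set $E$.}
Since $\tau(H)=0$, there is an open set $O$, relatively compact in the interior of $\{\chi=1\}\setminus H$, with $\tau(O)>M-\e$. Put
$$E=\{x\in O:\ u_\delta(x)>W(x)-\sqrt c/4\}.$$
By \eqref{eq:W}, near $\overline O$ the oscillation of $W$ on balls of radius comparable to $\delta$ is at most $Cc$, and $u_\delta\leq W+Cc$. Moreover every ball of radius comparable to $\gamma\delta$ contains a point where $u_\delta\geq W-Cc$. The submean inequality at such a point shows that the mean of $|W-u_\delta|$ on these balls is at most $Cc$. Since $\tau''_\delta$ is a convolution at the scale $\gamma\delta$, Markov's inequality gives
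\begin{equation}\label{eq:E}
\tau''_\delta(E)\geq M-\e-C\sqrt c .
\end{equation}

\step{Step 4: extending the translates.}
Let $g\leq0$ be a quasi-plurisubharmonic function on $Y$ that is smooth outside $H$ and tends to $-\infty$ along $H$ \cite[Lemma 2.1]{DP}. Put
$$\psi=\sqrt c\,(2\chi-1)+c'g.$$
We choose $c'>0$ so small that $dd^c\psi\geq-C\sqrt c\,\beta$, and that $\psi\geq\sqrt c/2$ near $\overline O$. The open set $P=\{\psi>-\sqrt c/2\}$ is relatively compact in $U\setminus H$, and it does not depend on $\delta$. For $|\zeta|\leq2\delta$ define
$$W_\zeta=\max(W,\ u_\delta\circ T_\zeta+\psi)\ \text{ on }P,\qquad W_\zeta=W\ \text{ on }Y\setminus P.$$
On $\partial P$, \eqref{eq:W} gives $u_\delta\circ T_\zeta+\psi\leq W+Cc-\sqrt c/2<W$. So $W_\zeta$ is continuous, and for a suitable $C$ the current
$$\beta_\zeta=(1+C\sqrt c)\beta+dd^cW_\zeta$$
is positive. On $T_\zeta^{-1}E$ we have $u_\delta\circ T_\zeta+\psi\geq W-Cc+\sqrt c/4>W$. Hence $\beta_\zeta\geq T_\zeta^*\beta_\delta$ on that open set, after increasing $C$.

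Since $\beta_\zeta$ has continuous potentials, the measure $S^-\wedge\beta_\zeta^p$ is well defined, positive, and its mass is computed in cohomology. Therefore
$$\int_{T_\zeta^{-1}E}S^-\wedge T_\zeta^*\beta_\delta^p\leq\int_YS^-\wedge\beta_\zeta^p=(1+C\sqrt c)^p\int_YS^-\wedge\beta^p .$$
Averaging in $\zeta$ gives the same bound for $\int_EA^-\wedge\beta_\delta^p$. The argument for $A^+$ is identical. Insert these bounds and \eqref{eq:E} into \eqref{eq:cs}, then let $c\to0$ and finally $\e\to0$.
\end{proof}

We shall use the theorem in the following form.

\begin{cor}\label{cor:bezout}
Let $\tau$ be subordinate to $(S^-,S^+)$, let $\beta$ be a closed semipositive $(1,1)$-form, and let $Z$ be a countable union of proper analytic subsets of $Y$. Then, with $H$ ranging over proper analytic subsets,
$$\inf_H\tau(U\setminus H)\int_Y\beta^k\leq\binom kp\int_{Y\setminus Z}S^-\wedge\beta^p\int_{Y\setminus Z}S^+\wedge\beta^q .$$
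\end{cor}

\begin{proof}
Restrict $\tau$ to the complement of the union of a minimizing sequence of sets $H$. The restriction charges no proper analytic subset, and its mass is the infimum. If $Z$ is analytic, the currents $\mathbf 1_{Y\setminus Z}S^\pm$ are closed by the Skoda--El Mir theorem. We apply Theorem \ref{thm:bezout} to them on $U\setminus Z$, after adding a small K\"ahler form to $\beta$. The general case follows by letting $Z$ increase.
\end{proof}

\section{The squaring inequality}\label{sec:squaring}

\begin{pro}\label{prop:square}
For $0<\rho<\rho'\leq r$ and $\e>0$, we have $D_\infty\,V(\rho,3\e)\leq V(\rho',\e)^2$.
\end{pro}

\begin{proof}
Put $V'=V(\rho',\e)$. By the definition of $V'$, Lemma \ref{lem:nest} and a diagonal argument, there are integers $n_i\to\infty$ and sets $E_i$ with $\hn(E_i)\geq1-\e$ such that
\begin{equation}\label{eq:opt}
\limsup_{i\to\infty}\la^{-n_i}\mu_{n_i}\big(\cY^\ell_{n_i}(E_i,\rho')\big)\leq V'\quad\text{for every }\ell .
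\end{equation}
Fix $\gamma>0$. Choose $\ell_0$ so large that $\hn(R_{\ell_0})\geq1-\e/2$, and that the term $\ell=\ell_0$ in the definition of $V(\rho,3\e)$ exceeds $V(\rho,3\e)-\gamma$. Fix $N$, and put $m_i=n_i-N$. Below, limits in $i$ or $j$ are taken along a fixed nonprincipal ultrafilter.

Let $Y$ be a K\"ahler desingularization of $\Gamma_{[0,N]}$, with K\"ahler form $\beta_Y$. The coordinate $y_0$ identifies $Y$ with $X$ outside proper analytic subsets.

\step{Step 1: two closed currents.}
Put
$$\cX_i^-=\{x\in R_{\ell_0}:\ \sigma^{-m_i}x\in E_i\cap R_{\ell_0}\},\qquad\cX_j^+=\{x\in E_j\cap R_{\ell_0}:\ \sigma^{n_j}x\in R_{\ell_0}\}.$$
Choose two monotone Lipschitz functions with values in $[0,1]$. The first, $\chi_1$, equals $1$ on $[0,(\rho+\rho')/2]$ and $0$ on $[\rho',\infty]$. The second, $\chi_2$, equals $0$ on $[0,\varsigma_{\ell_0}/4]$ and $1$ on $[\varsigma_{\ell_0}/2,\infty)$. For $\ell\geq\ell_0$ define
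\begin{align*}
h^-_{i,\ell}(y)&=\chi_1\Big(\inf_{x\in\cX_i^-}\ \max_{-m_i+\ell_0\leq u\leq-\ell}d(y_u,x_u)\Big)\,\chi_2\Big(\min_{0\leq u\leq L_{\ell_0}}\dist(y_{-m_i+u},\Sigma)\Big),\\
h^+_{j,\ell}(y)&=\chi_1\Big(\inf_{x\in\cX_j^+}\ \max_{\ell\leq u\leq n_j-\ell_0}d(y_u,x_u)\Big)\,\chi_2\Big(\min_{0\leq u\leq L_{\ell_0}}\dist(y_{n_j-u},\Sigma)\Big).
\end{align*}
Let $S^-_{i,\ell}$ be the direct image on $Y$ of the form $\la^{-m_i}h^-_{i,\ell}\,\omega_{-m_i}^q$ on $\Gamma_{[-m_i,N]}$. Let $S^+_{j,\ell}$ be the direct image on $Y$ of the form $\la^{-n_j}h^+_{j,\ell}\,\omega_{n_j}^p$ on $\Gamma_{[0,n_j]}$. The exchange principle allows us to replace $\beta_Y$ by $\omega_0$, so by Lemma \ref{lem:degrees} these currents have bounded mass. They increase with $\ell$. Hence
$$S^-=\lim_{\ell\to\infty}\lim_iS^-_{i,\ell},\qquad S^+=\lim_{\ell\to\infty}\lim_jS^+_{j,\ell}$$
are strongly positive currents on $Y$, of bidimensions $(p,p)$ and $(q,q)$.

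Let us show that they are closed. For large $i$, the function $h=h^-_{i,\ell}$ depends only on the coordinates in $[-m_i,-\ell]$. It is Lipschitz for the maximum of their distances, with a constant independent of $i$ and $\ell$. Hence $\sqrt{-1}\,\partial h\wedge\bar\partial h\leq C\sum_{u=-m_i}^{-\ell}\omega_u$ almost everywhere. By Lemma \ref{lem:degrees},
$$\la^{-m_i}\int\sqrt{-1}\,\partial h\wedge\bar\partial h\wedge\omega_{-m_i}^q\wedge\beta_Y^{p-1}\leq C_N\sum_{u\leq-\ell}\theta^{|u|}\leq C_N\theta^\ell .$$
By the Cauchy--Schwarz inequality, $dS^-_{i,\ell}$ has mass $O(\theta^{\ell/2})$, uniformly in $i$. So $dS^-=0$. The argument for $S^+$ is symmetric, and there is nothing to prove for it if $q=0$.

\step{Step 2: their masses.}
For $u\in\Z$, let $Z_u\subset Y$ be the set of points whose image in $\Gamma_{[0,N]}$ extends to an orbit with $y_u\in\Sigma$. It is a proper analytic subset. Put $Z=\bigcup_uZ_u$. We claim that
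\begin{equation}\label{eq:mass}
\int_{Y\setminus Z}S^-\wedge\omega_N^p\leq\la^NV',\qquad\int_{Y\setminus Z}S^+\wedge\omega_0^q\leq V'.
\end{equation}
Fix $\ell$. Let $0\leq\varphi\leq1$ be a continuous function on $Y$ whose support misses $Z_u$ for $|u|\leq L_{\ell+N}$. Orbits above this support stay at a definite distance from $\Sigma$ at those times. Consider such an orbit $y\in\Gamma_{[-m_i,N]}$ with $h^-_{i,\ell}(y)>0$. It satisfies the hypotheses of Lemma \ref{lem:nest} with $\ell^-=\ell_0$, $\ell^+=\ell+N$ and some $x\in\cX_i^-$. So there is $\ell'$, independent of $i$, such that for large $i$ the translate of $y$ to $[0,n_i]$ lies in $\cY^{\ell'}_{n_i}(E_i,\rho')$. By \eqref{eq:opt},
$$\lim_i\int\varphi\,S^-_{i,\ell}\wedge\omega_N^p\leq\la^NV'.$$
Letting $\varphi$ increase, and then $\ell$, gives the first inequality in \eqref{eq:mass}. The second is proved in the same way.

Now put $\beta=\omega_0+\omega_N$. By Lemma \ref{lem:degrees}, the other terms in the expansion of $\int S^-\wedge\beta^p$ are $O(\la^N\theta^N)$, and those in $\int S^+\wedge\beta^q$ are $O(\theta^N)$, with constants independent of $N$. Therefore
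\begin{equation}\label{eq:beta}
\int_{Y\setminus Z}S^-\wedge\beta^p\int_{Y\setminus Z}S^+\wedge\beta^q\leq\la^N(V'+C\theta^N)^2,\qquad\int_Y\beta^k\geq\binom kpD_N .
\end{equation}

\step{Step 3: their intersection.}
Let $\cY_{ij}\subset\Gamma_{[-m_i,n_j]}$ be the set of orbits that are $\ell_0$-attached with precision $\rho$ to a point of $\cX_i^-\cap\cX_j^+$. Let $\tau_{ij}$ be the image under $y_0$ of the restriction of $\la^{-m_i-n_j}\mu_{[-m_i,n_j]}$ to $\cY_{ij}$. Put $\tau=\lim_i\lim_j\tau_{ij}$. This is a finite measure on $X$.

We first show that for every proper analytic subset $H$ of $X$,
\begin{equation}\label{eq:tau}
\tau(X\setminus H)\geq V(\rho,3\e)-\gamma .
\end{equation}
By Proposition \ref{prop:fine}(c) and stationarity, there are $n$ and a compact set $E$ with $\hn(E)\geq1-\e/2$ such that $y_0\notin H$ for all $x\in E$ and $y\in A^0_{[-n,n]}(x)$. These points $y_0$ form a compact set $K\subset X\setminus H$. The set
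$$\{x\in E\cap E_j\cap R_{\ell_0}:\ \sigma^{-m_i}x\in E_i\}$$
has measure at least $1-3\e$. When $i$ and $j$ are large, every orbit on $[-m_i,n_j]$ that is $\ell_0$-attached with precision $\rho$ to a point of this set belongs to $\cY_{ij}$ and has $y_0\in K$. By the choice of $\ell_0$ we get $\tau_{ij}(K)\geq V(\rho,3\e)-\gamma$. Since $K$ is closed, \eqref{eq:tau} follows.

Take a finite disjoint union of coordinate domains that has full $\tau$-measure, and remove from it the analytic set over which $Y\to X$ is not an isomorphism. This gives an open set $U$, which we view in both $X$ and $Y$, and an embedding $z:U\to\C^k$. We claim that $\tau|_U$ is subordinate to $(S^-,S^+)$.

Let $O\Subset U$ be open, let $F_0\subset O$ be compact, and let $F\subset O$ be a compact neighborhood of $F_0$. Let $0\leq\varphi\leq1$ be smooth, with compact support in $O$, and equal to $1$ near $F$. The orbits in $\cY=\cY_{ij}\cap\{y_0\in F\}$ are $\ell_0$-admissible for a single cut at time $0$. If $\e'$ is small, independently of $i$ and $j$, then every pseudo-orbit $(y^-,y^+)\in\cY^{\e'}$ satisfies
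$$h^-_{i,\ell_0}(y^-)=h^+_{j,\ell_0}(y^+)=\varphi(y^+_0)=1.$$
Integrating a current against $\Theta_{1,\delta}$ in the variable $y^-_0$ amounts to convolving it with $\phi_\delta$. So Proposition \ref{prop:glue} gives, for $\delta\leq\delta_0$ and for $i,j$ large,
$$(1-\e')\,\tau_{ij}(F)\leq\int\varphi\,(S^-_{i,\ell_0}*\phi_\delta)\wedge S^+_{j,\ell_0}.$$
For fixed $\delta$, the right hand side is weakly continuous in each current separately. Taking the limit in $j$ and then in $i$, we get $(1-\e')\tau(F_0)\leq\tau_\delta(O)$ for all $\delta\leq\delta_0$. This proves the claim.

\step{Step 4: conclusion.}
Apply Corollary \ref{cor:bezout}, using \eqref{eq:beta} and \eqref{eq:tau}. The binomial coefficients cancel, and
$$\big(V(\rho,3\e)-\gamma\big)\,D_N\leq\la^N(V'+C\theta^N)^2 .$$
It remains to let $N\to\infty$ and $\gamma\to0$.
\end{proof}

\section{End of the proof of Theorem \ref{thm:main}}\label{sec:end}

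Fix $\rho\in(0,r]$. By Proposition \ref{prop:positive}, $c=V(\rho/2,1/100)$ is positive. Apply Proposition \ref{prop:square} $J$ times, with radii decreasing from $\rho$ to $\rho/2$. We obtain
$$V(\rho,3^{-J}/100)\geq D_\infty\,(c/D_\infty)^{2^{-J}}.$$
Therefore
\begin{equation}\label{eq:full}
\lim_{\e\to0}V(\rho,\e)=D_\infty\qquad\text{for every }\rho\in(0,r].
\end{equation}

Let $\varphi$ be a continuous function on $X$, with modulus of continuity $w_\varphi$. Let $E_n$ be the set of $x$ such that the average of $\varphi(x_j)$ over $0\leq j<n$ is within $\rho$ of $\int\varphi\,d\nu$. By the ergodic theorem, $\hn(E_n)\to1$. For $y\in\cY_n^\ell(E_n,\rho)$, the average of $\varphi(y_j)$ is within $\rho+w_\varphi(\rho)+O(\ell/n)$ of $\int\varphi\,d\nu$. By \eqref{eq:full}, if $\ell$ is large and then $n$ is large, this set carries a fraction of the mass of $\mu_n$ that is arbitrarily close to $1$. Hence
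$$\limsup_{n\to\infty}\Big|\int\varphi\,d\nu_n-\int\varphi\,d\nu\Big|\leq\rho+w_\varphi(\rho).$$
Since $\rho$ is arbitrary, $\nu_n\to\nu$.

The sequence $(\nu_n)$ does not depend on $\nu$, so there is at most one ergodic measure of maximal entropy. Almost every ergodic component of a measure of maximal entropy has maximal entropy. This proves uniqueness and item \emph{i}. Item \emph{ii} was observed after Proposition \ref{prop:fine}.

For item \emph{iii} we use an argument of Ledrappier \cite{Le}. The dynamical degrees of $f\times f$ are the numbers $\max_{i+j=s}\la_i\la_j$. So $f\times f$ is cohomologically hyperbolic, with largest degree $\la^2$. The self-joining of $\hn$ that is relatively independent over the Pinsker factor has entropy $2\log\la$, and so does $\hn\otimes\hn$. Both are natural extensions of invariant measures of $f\times f$. By uniqueness they coincide, so the Pinsker factor is trivial. This is the $K$ property. \qed

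\end{document}
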